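\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cC{\mathcal{C}}
\def\cP{\mathcal{P}}
\def\cW{\mathcal{W}}
\def\div{\operatorname{div}}

\begin{document}
\title{Non-uniqueness of Entropy Solutions for the Kuznetsov Equation and the $p$-System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the solutions of the inviscid Kuznetsov equation after their blow-up time. The equation has an exact convex energy, and the natural admissibility condition is the local energy inequality. We prove that this condition does not determine the solution, in any space dimension, although the flow is irrotational and genuinely non-linear. Infinitely many entropy solutions branch off from every shock of a small solution. In one dimension, all small, non-zero, smooth and compactly supported data have infinitely many global solutions which conserve the energy locally. The proof requires one explicit coefficient to be non-zero. It also gives the non-uniqueness of bounded entropy solutions for the one-dimensional isentropic and full Euler equations of a polytropic gas with $\gamma\ne3$.
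\end{abstract}

\section{Introduction}

Sound of finite amplitude in a thermo-viscous fluid is described by the Kuznetsov equation~\cite{Kuz} for the velocity potential,
\begin{align}
&u_{tt}-c^2\Delta u-\nu\varepsilon\Delta u_t=\alpha\varepsilon u_tu_{tt}+\beta\varepsilon\nabla u\cdot\nabla u_t,\qquad x\in\R^n,\label{kuz}\\
&u(0,x)=u_0(x),\qquad u_t(0,x)=u_1(x).\label{ci}
\end{align}
The physical coefficients are $\alpha=(\gamma-1)/c^2$ and $\beta=2$, while $\beta=0$ gives the Westervelt equation. Dekkers and Rozanova-Pierrat~\cite{DRP} study this Cauchy problem for regular solutions. They address global existence for small data when $\nu>0$ (see also~\cite{BW}). For $\nu=0$ they estimate the lifespan and state a stability estimate between a regular solution and a less regular one. For $\nu=0$ and $n\le3$, small regular solutions do blow up~\cite{Lax,Alinhac}. We ask whether the Cauchy problem remains well posed after that time.

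If $\nu=0$, the function $\varepsilon c^{-2}u(t,cx)$, which we denote again by $u$, solves
\begin{equation}\label{W}
\partial_t\Big(r(u_t)-\frac\beta2|\nabla u|^2\Big)=\Delta u
\end{equation}
with $r(p)=p-\frac12\alpha c^2p^2$. We treat Eq.~\eqref{W} for any $\beta\in\R$ and any $r\in C^\infty(\R)$ with $r(0)=0$, $r'(0)=1$ and
\begin{equation}\label{H}
\kappa:=\frac{\beta-r''(0)}2>0,\qquad \Gamma:=r'''(0)+6\beta\kappa-7\kappa^2\ne0 .
\end{equation}
The first condition is genuine non-linearity. For the Kuznetsov equation $\Gamma=\frac\kappa2(5\beta-7\alpha c^2)$. Hence \eqref{H} holds for the physical coefficients whenever $\gamma\ge1$ and $\gamma\neq\frac{17}7$, and for the Westervelt equation with $\alpha>0$.

We write $z=(p,v)=(u_t,\nabla u)=\partial u$ and $z_0=(u_1,\nabla u_0)$, and we set
\begin{equation}\label{defs}
R(z)=r(p)-\frac\beta2|v|^2,\quad h(p)=\int_0^pe^{\beta s}ds,\quad \cE(z)=\int_0^ph(s)r'(s)\,ds+\frac12|v|^2 .
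\end{equation}
The energy $\cE$ is uniformly convex near $0$. It is conserved by smooth solutions and dissipated by viscosity (see Section~\ref{sec2}).

\begin{definition}\label{def}
A Lipschitz function $u$ on $[0,T[\times\R^n$ with $u(0)=u_0$ is an entropy solution of \eqref{W}, \eqref{ci} if, for all $\varphi\in C_c^\infty([0,T[\times\R^n)$,
\begin{align}
\iint\big(R(z)\varphi_t-v\cdot\nabla\varphi\big)+\int R(z_0)\varphi(0)&=0,\label{weak}\\
\iint\big(\cE(z)\varphi_t-h(p)v\cdot\nabla\varphi\big)+\int\cE(z_0)\varphi(0)&\ge0\qquad\text{if }\varphi\ge0.\label{ent}
\end{align}
It is conservative if \eqref{ent} is an equality. A point $(t_0,x_0)$ with $t_0>0$ is a shock point if, near it, $\partial u$ is continuous up to a $C^2$ hypersurface from both sides, and the two limits at $(t_0,x_0)$ are different.
\end{definition}

For $n=1$ and $\beta=0$, Eq.~\eqref{W} is the $p$-system and \eqref{ent} is its physical entropy inequality. For one-dimensional systems, entropy solutions of small total variation are unique~\cite{Bbook,BG}. For genuinely non-linear $2\times2$ systems, Chen, Krupa and Vasseur~\cite{CKV} extended this uniqueness to bounded competitors which have strong traces on Lipschitz curves. Whether a strictly hyperbolic system with a strictly convex entropy can have two bounded entropy solutions with the same data is one of the open problems in Bressan's survey~\cite{Bsurvey}.

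For the Euler equations in dimension $n\ge2$, non-uniqueness was found by De Lellis and Sz\'ekelyhidi~\cite{DLS}. It holds for Lipschitz data~\cite{CDK} and for all isentropic Riemann problems containing a shock~\cite{KM}. These constructions use oscillations of the vorticity, a linearly degenerate mode which Eq.~\eqref{W} does not have.

Following DiPerna~\cite{DP85}, Kirchheim, M\"uller and \v Sver\'ak~\cite[Section~7]{KMS} wrote the $p$-system with its energy as a differential inclusion, and asked whether its rank-one convex hull is locally trivial. Lorent and Peng~\cite{LP1} found non-trivial null Lagrangian measures on this set. On the other hand, the $T_4$ and $T_5$ configurations on which convex integration is usually based have been excluded~\cite{LP2,JT,KS}. The non-unique one-dimensional solutions of Krupa~\cite{Krupa} and of Chen, Vasseur and Yu~\cite{CVY} satisfy admissibility conditions on their jumps, but come without an entropy inequality.

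Our main result is the following.

\begin{theorem}\textbf{(Acoustic case)}\label{Th1}
Assume \eqref{H}, and let $n\ge1$ and $\mu>0$. There exists $\delta>0$ such that the following statements hold, with $|\partial u|\le\mu$ for all the solutions constructed.
\begin{enumerate}
\item Let $u$ be an entropy solution on $[0,T[$ with $|\partial u|\le\delta$, and let $O$ be a neighbourhood of a shock point $(t_0,x_0)$. Then for some $T'>t_0$ there are infinitely many entropy solutions on $[0,T'[$ which have the same data as $u$ and coincide with $u$ outside $O\cap\{t>t_0\}$.
\item Let $n=1$, and let $z_0\in L^1(\R)$ have total variation at most $\delta$. Then there is a global conservative solution. If $z_0$ is compactly supported and not zero, there are infinitely many.
\item Let $n\ge2$, and let $f,g\in C_c^\infty(\R)$ be not both zero, with $(g,f')$ of total variation at most $\delta$. For all large $\ell$, the data $u_0=f(|x|-\ell)$, $u_1=g(|x|-\ell)$ in $C_c^\infty(\R^n)$ have infinitely many entropy solutions on some interval $[0,T'[$.
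\item Every $C^2$ solution $\bar u$ of the linear wave equation on $\R^{1+n}$ with $|\partial\bar u|\le\delta$ is a uniform limit of Lipschitz solutions of \eqref{W} on $\R^{1+n}$ which satisfy $\partial_t\cE=\div(hv)$.
\end{enumerate}
\end{theorem}

For small $\mu$, weak-strong uniqueness~\cite[Chapter~5]{Daf} forces the solutions of Points~2 and~3 to agree with the regular solution as long as it exists. Thus this uniqueness principle cannot be extended to solutions with shocks. Point~4 shows that the class of entropy solutions is not weakly closed.

The same proof applies to one-dimensional gas dynamics. In Lagrangian coordinates, with $P=\tau^{-\gamma}$ and an internal energy $e_i$ such that $e_i'=-P$, the system and its entropy inequality are
\begin{equation}\label{psys}
\tau_t-U_x=0,\qquad U_t+P_x=0,\qquad \big(\tfrac12U^2+e_i(\tau)\big)_t+(PU)_x\le0 .
\end{equation}

\begin{theorem}\textbf{(Gas dynamics)}\label{Th2}
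Let $\gamma\ge1$, $\gamma\ne3$. In the class of global weak solutions with $U$, $\tau$ and $1/\tau$ bounded, the following statements hold, in Lagrangian and in Eulerian coordinates.
\begin{enumerate}
\item If the self-similar solution of a Riemann problem contains a shock, of any strength, then \eqref{psys} has infinitely many solutions with these data.
\item Every non-zero, compactly supported perturbation of a constant state with small total variation has infinitely many solutions with equality in \eqref{psys}.
\item For $\gamma>1$, the solutions of Point~2 solve the full Euler equations with constant specific entropy. Hence bounded entropy solutions of the one-dimensional full Euler equations are not unique, even for small smooth data.
\end{enumerate}
\end{theorem}

Theorem~\ref{Th2} answers the question in~\cite{Bsurvey}, and Remark~\ref{remKMS} answers that of~\cite{KMS} under \eqref{H}. We do not treat the case $\Gamma=0$. The $p$-system has further, non-physical, convex entropies, and we do not impose their inequalities. Nor do we claim that our solutions are limits of viscous ones, a class in which uniqueness of shocks may hold~\cite{CCVW}.

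Let us describe the mechanism. A thin compression pulse of height $a$ is bounded by a shock, which loses energy at a rate of order $a^3$, and by an expansion jump, which gains it. Both jumps become conservative if the pulse is filled with much finer sound waves, of energy density of order $a^3$, which run backwards and carry the energy from one jump to the other. These finer waves are in turn made of smaller pulses, and so on. The condition $\Gamma\ne0$ makes the set of states reached in this way open, so that the pulses can be localized. The resulting laminates have infinite order, like the staircase laminates of Faraco~\cite{Faraco}. The passage from laminates to solutions follows M\"uller and \v Sver\'ak~\cite{MS}, and the use of subsolutions follows~\cite{DLS,CDK}.

Section~\ref{sec2} contains the energy identity and the jump relations. In Section~\ref{sec3} we turn subsolutions into solutions, using a computation given in Appendix~\ref{app}. Theorems~\ref{Th1} and~\ref{Th2} are proved in Sections~\ref{sec4} and~\ref{sec5}.

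\section{Preliminary remarks on the energy and on jumps}\label{sec2}

Since $h'=1+\beta h$ and $v_t=\nabla p$, every smooth function $u$ satisfies
\begin{equation}\label{id}
\partial_t\cE-\div(hv)=h(p)\,(\partial_tR-\div v).
\end{equation}
A viscous term $\nu\Delta p$ on the right of \eqref{W} therefore contributes $\nu\div(h\nabla p)-\nu h'|\nabla p|^2$ to the energy balance. This explains the sign in \eqref{ent}.

We now regard the non-linear quantities as independent unknowns. A \emph{state} is a point $X=(z,\rho,e,F)\in\R^{1+n}\times\R\times\R\times\R^n$. Its \emph{defect} is
$$
\cD(X)=(d,E,J)=\big(\rho-R(z),\ e-\cE(z),\ F+h(p)v\big),
$$
and we set $K=\{\cD=0\}$. A \emph{subsolution} is a bounded field $X=(\partial u,\rho,e,F)$, with $u(0)=u_0$, which satisfies \eqref{weak}--\eqref{ent} with $(\rho,e,F)$ in place of $(R(z),\cE(z),-h(p)v)$ in the space-time integrals. In particular,
\begin{equation}\label{lin}
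\partial_t\rho=\Delta u,\qquad \partial_te+\div F\le0 .
\end{equation}
A subsolution with values in $K$ is an entropy solution.

For $\Psi=(\psi,G)$ with values in $\R\times\R^n$, put
$$
\cP\Psi=(\psi_{tt},\nabla\psi_t,\Delta\psi,-\div G,G_t),\qquad \|\Psi\|_*=\|\psi\|_{C^1}+\|G\|_{C^0}.
$$
Adding $\cP\Psi$ to $X$, and $\psi_t$ to $u$, changes neither $\partial_t\rho-\Delta u$ nor $\partial_te+\div F$. If $\Psi$ depends only on $t-\xi\cdot x$, then $\cP\Psi$ takes its values in the cone
$$
\Lambda=\big\{(a,-a\xi,a|\xi|^2,\xi\cdot f,f):\ a\in\R,\ \xi,f\in\R^n\big\}.
$$

Let $X$ and $X+Y$ be two states, where $Y=(a,-a\xi,Y_\rho,Y_e,Y_F)$. We compute the conditions for $Y\in\Lambda$. Set
$$
(d_*,E_*,J_*)=\cD(X+Y)-\cD(X),\qquad (H_d,H_E,H_J)=D\cD(X)Y .
$$
For any triple $(d,E,J)$ we write, with $p$ taken from $X$,
$$
\tilde E=\frac{E-h(p)d}{h'(p)},\qquad \tilde J=\frac J{h'(p)} .
$$
From $h(p+s)-h(p)=h'(p)h(s)$ we obtain the exact formulas
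\begin{equation}\label{Hform}
\begin{aligned}
H_d&=r(p+a)-r(p)-r'(p)a-\tfrac\beta2a^2|\xi|^2+d_*,\\
\tilde H_E&=\int_0^ah(s)r'(p+s)\,ds+\tfrac12a^2|\xi|^2+\tilde E_*,\\
\tilde H_J&=ah(a)\xi-(h(a)-a)v+\tilde J_* .
\end{aligned}
\end{equation}
Moreover, with $r'$, $h$, $h'$ evaluated at $p$,
$$
Y_\rho=H_d+a(r'+\beta v\cdot\xi),\quad Y_e=H_E+a(hr'-v\cdot\xi),\quad Y_F=H_J+a(h\xi-h'v).
$$
Let $Q=|\xi|^2-\beta v\cdot\xi-r'(p)$. The first jump relation, $Y_\rho=a|\xi|^2$, then reads
\begin{equation}\label{J1}
aQ=H_d .
\end{equation}
When it holds, $Y_e-\xi\cdot Y_F=h'(p)(\tilde H_E-\xi\cdot\tilde H_J)$. For bounded $z$ and $\xi$, Taylor's formula gives
\begin{equation}\label{J2}
\tilde H_E-\xi\cdot\tilde H_J=-\tfrac12a^2Q+a^3B+\tilde E_*-\xi\cdot\tilde J_*+O(a^4),
\end{equation}
where $B=\frac\beta6r'+\frac13r''-\frac\beta2|\xi|^2+\frac{\beta^2}6v\cdot\xi$. For $z=0$ and $|\xi|=1$ we have $B=-\frac23\kappa$.

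Let us apply this to a shock of a solution with $|\partial u|\le\delta$. The jump of $\partial u$ is normal to the shock. Its first component $a$ is not zero, since otherwise \eqref{weak} would force the jump of $v$ to vanish too. So the jump has the form $a(1,-\xi)$, and \eqref{J1} holds with $d_*=0$. This gives first $|\xi|=1+O(\delta)$, and then $Q=(-\kappa+O(\delta))a$. By \eqref{J2},
\begin{equation}\label{shock}
Y_e-\xi\cdot Y_F=\Big(-\frac\kappa6+O(\delta)\Big)a^3\neq0 .
\end{equation}
Thus the shock has speed $1+O(\delta)$, and near a shock point an entropy solution dissipates energy on the shock with a density bounded from below.

\section{From subsolutions to solutions}\label{sec3}

\subsection{Splitting of states}

For small $z$ put $q=(r'(p)+\beta^2|v|^2/4)^{1/2}$. We define a linear map $A(z):(d,E,J)\mapsto(M,W,S)$ by
\begin{equation}\label{A}
M=\frac{\tilde E-\frac\beta2v\cdot\tilde J}{q^2},\qquad W=\frac{\tilde J}q,\qquad
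S=\frac6\Gamma\Big(d+\beta\tilde E-\frac{r''(p)+\beta r'(p)}2M\Big).
\end{equation}
It is smooth in $z$, and it is invertible for small $z$ because
\begin{equation}\label{A0}
A(0)(d,E,J)=\Big(E,\ J,\ \frac6\Gamma(d+\kappa E)\Big).
\end{equation}
We set $\cN(X)=A(z)\cD(X)$. One may think of $M$, $W$ and $S$ as the variance, the energy flux and the third moment of unresolved oscillations. The next proposition constructs one pulse.

\begin{proposition}\label{pulse}
Let $L=100\kappa$. Let $X$ be a state and let $a>0$, with $\epsilon:=|z|+a$ sufficiently small. Suppose that
$$
\cN(X)=M(1,w\omega,y),\qquad |\omega|=1,\quad 0\le M\le La^3,\quad 0\le w\le2,\quad |y|\le4a,
$$
and let $|y_1|\le4a$. Then there is $Y\in\Lambda$ with $|Y|\le Ca$, whose $z$-component $a(1,-\xi)$ has norm at most $2a$, such that
\begin{align}
\cN(X+Y)&=M_1(1,-\omega,y_1),\qquad M_1=\frac{1-w}2M+\Big(\frac\kappa{12}+O(\epsilon)\Big)a^3,\label{p1}\\
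D\cN(X)Y&=g\,a^2\Big[\Big(1,\ \big(1+\tfrac\kappa2a\big)\omega,\ a\Big)+O(\epsilon a)\Big],\label{p2}
\end{align}
with a scalar $g=1+O(a)$. All constants depend only on $r$, $\beta$ and $n$.
\end{proposition}

The proof is in Appendix~\ref{app}. Fix a small $a_0>0$ and set $a_k=(9/10)^ka_0$. Let $\cU_k$ be the set of states such that $\cN(X)=(M,W,S)$ satisfies
\begin{equation}\label{Uk}
\begin{gathered}
0<M<La_k^3,\qquad |W|<\Big(1+\frac\kappa4a_k\Big)M,\qquad |S-3a_kM|<a_kM,\\
|z|+\frac{4M}{a_k}<111a_0-110a_k .
\end{gathered}
\end{equation}
The set $\cU=\bigcup_{k\ge0}\cU_k$ is open and bounded. On it, $|z|<111a_0$ and $|\cD|\le CM$.

\begin{proposition}\label{split}
If $a_0$ is small enough, every $X\in\cU$ is the barycentre of a probability measure $\pi$ carried by two points $X_0,X_1\in\cU$, such that
$$
X_1-X_0\in\Lambda,\qquad \int p^2d\pi-p(X)^2=a_0M(X).
$$
\end{proposition}

\begin{proof}
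Let $X\in\cU_k$ and write $\cN(X)=M(1,w\omega,y)$ with $w\ge0$ and $|\omega|=1$. Choose
$$
a=a_k\ \text{ if }y\le3a_k,\qquad a=5a_k\ \text{ if }y>3a_k,\qquad y_1=3a_{k+1}.
$$
Proposition~\ref{pulse} applies with $\epsilon=O(a_0)$. We set
$$
\lambda=\frac{a_0M}{a^2},\qquad X_0=X-\lambda Y,\qquad X_1=X+Y,\qquad \pi=\frac{\delta_{X_0}+\lambda\delta_{X_1}}{1+\lambda}.
$$
The barycentre of $\pi$ is $X$, and the variance of $p$ is $\lambda a^2=a_0M$.

\medskip\noindent\textbf{Step 1: $X_1\in\cU_{k+1}$.}
Since $-\frac\kappa4a_0\le1-w\le1$ and $M\le La^3$, Eq.~\eqref{p1} gives
$$
0<M_1\le\frac M2+\frac\kappa6a^3\le\Big(50+\frac{125}6\Big)\kappa a_k^3<72.9\,\kappa a_k^3=La_{k+1}^3 .
$$
The conditions on $W$ and $S$ hold by the form of \eqref{p1}. Finally,
$$
|z(X_1)|+\frac{4M_1}{a_{k+1}}\le|z|+10a_k+4La_{k+1}^2<111a_0-99a_k=111a_0-110a_{k+1}.
$$

\noindent\textbf{Step 2: $X_0\in\cU_k$.}
We have $\cN(X_0)=\cN(X)-\lambda D\cN(X)Y+O(\lambda^2a^2)$ and $\lambda\le La_0a$. Hence \eqref{p2} gives
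$$
\cN(X_0)=M\big[(1,w\omega,y)-\theta(1,w_*,y_*)\big],
$$
where
$$
\frac{a_0}2\le\theta\le2a_0,\qquad w_*=\Big(1+\frac\kappa2a\Big)\omega+O(a_0a),\qquad y_*=a+O(a_0a).
$$
The first component is $(1-\theta)M\in\,]0,La_k^3[$.

If $w\ge\theta(1+\frac\kappa2a)$, then
$$
|w\omega-\theta w_*|\le w-\theta\Big(1+\frac\kappa4a\Big)<(1-\theta)\Big(1+\frac\kappa4a_k\Big).
$$
Otherwise $|w\omega-\theta w_*|\le2\theta$, and the same strict bound holds. This is the condition on $W$.

Put $\hat y=y/a_k-3$ and $\hat y_*=y_*/a_k-3$. By the choice of $a$ we have $\hat y\hat y_*\ge0$ and $|\hat y_*|=2+O(a_0)$. As $|\hat y|<1$,
$$
|\hat y-\theta\hat y_*|\le\max\big(|\hat y|-\theta|\hat y_*|,\ \theta|\hat y_*|\big)<1-\theta .
$$
This is the condition on $S$.

Lastly, $|z|$ increases by at most $2\lambda a\le2a_0M/a_k$, while $4M/a_k$ decreases by $4\theta M/a_k\ge2a_0M/a_k$.
\end{proof}

\subsection{Convex integration}

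Given $\mu>0$, we fix $a_0$ so small that Proposition~\ref{split} holds, that $111a_0\le\mu$, and that $\cE$ is uniformly convex on $\{|z|\le111a_0\}$. Let $\cV$ be the union of the segments $[X_0,X_1]$ with $X_0,X_1\in\cU$ and $X_1-X_0\in\Lambda$. It is bounded and contains $\cU$. It is open, since both endpoints of a segment can be translated by the same small vector.

\begin{lemma}\label{cube}
Let $I$ be the open unit cube of $\R^{1+n}$. For every $X\in\cV$ and $\eta>0$ there is $\Psi\in C_c^\infty(I)$ such that $X+\cP\Psi$ takes its values in $\cV$, and
$$
\int_I|\cD(X+\cP\Psi)|\le\eta,\qquad \int_I|\cP\Psi|^2\le C\big(|\cD(X)|+\eta\big),
$$
where $C$ is independent of $X$ and $\eta$.
\end{lemma}

\begin{proof}
Split $X$ into the endpoints of a segment which contains it. This gives a probability measure $\pi_0$ carried by $\cU$. We obtain $\pi_{j+1}$ from $\pi_j$ by splitting each atom as in Proposition~\ref{split}. Then
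$$
\int p^2d\pi_{j+1}-\int p^2d\pi_j=a_0\int M\,d\pi_j .
$$
Since $p$ is bounded, the right-hand sides are summable. We can thus fix $j$ with $\int|\cD|\,d\pi_j\le\eta/2$.

Consider one splitting $\bar X=(1-\vartheta)X_0+\vartheta X_1$, where $0<\vartheta<1$ and $X_1-X_0=(a,-a\xi,a|\xi|^2,\xi\cdot f,f)$. Take a smooth periodic function $\phi$ with $-\vartheta\le\phi''\le1-\vartheta$, such that $\phi''$ equals its two extreme values on intervals which fill most of the period. Take $\chi\in C_c^\infty(I;[0,1])$ equal to $1$ on an open set which fills most of $I$. For
$$
\psi=ak^{-2}\chi\,\phi\big(k(t-\xi\cdot x)\big),\qquad G=fk^{-1}\chi\,\phi'\big(k(t-\xi\cdot x)\big)
$$
we have $\cP\Psi=\chi\phi''\,(X_1-X_0)+O(1/k)$, with no error on that open set. For large $k$, the field $\bar X+\cP\Psi$ stays in $\cV$. It equals $X_0$ and $X_1$ on open sets whose measures are as close as we wish to $1-\vartheta$ and $\vartheta$.

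We fill these two sets, up to a small measure, with finitely many disjoint cubes. In each cube we repeat the construction for the next splitting, using the scaling
\begin{equation}\label{scal}
(\psi,G)\mapsto\big(s^2\psi(\cdot/s),\ sG(\cdot/s)\big),
\end{equation}
which preserves the values of $\cP\Psi$. After $j+1$ steps the distribution of $X':=X+\cP\Psi$ is arbitrarily close to $\pi_j$ in total variation. This proves the first estimate.

The mean of $X'$ over $I$ is $X$. By the uniform convexity of $\cE$,
$$
\frac1C\int_I|z'-z|^2\le\int_I\cE(z')-\cE(z)=E(X)-\int_IE(X')\le|\cD(X)|+\eta .
$$
Moreover $|X'-X|\le C|z'-z|+|\cD(X)|+|\cD(X')|$, and $\cD$ is bounded on $\cV$. The second estimate follows.
\end{proof}

Set $\kappa_*=\kappa-\Gamma a_0/2$, and define
\begin{equation}\label{cone}
\cC=\big\{X:\ |z|<\epsilon_0,\quad 0<E<\epsilon_0,\quad |d+\kappa_*E|<\epsilon_0E,\quad |J|<(1+\epsilon_0)E\big\}.
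\end{equation}
By \eqref{A0}, on $\cC$ we have $\cN(X)=(E,J,3a_0E)+O(\epsilon_0E)$. We fix $\epsilon_0\in\,]0,\mu[$ so small that $\cC\subset\cU_0$. Note that in $\cC$ the energy defect may travel slightly faster than sound.

\begin{theorem}\label{hp}
Let $\Omega\subset\R^{1+n}$ be open. Let $X$ be a bounded field of states on $\Omega$, continuous at almost every point, with values in $K\cup\cC$ almost everywhere. For every $\eta>0$ there are $\Psi_j\in C_c^\infty(\Omega)$ with $\sum_j\|\Psi_j\|_*\le\eta$, such that
$$
X'=X+\sum_{j\ge1}\cP\Psi_j
$$
converges boundedly and almost everywhere, and $X'\in K$ almost everywhere. At almost every point, either $X'=X$ or $|z'|\le\mu$. If $\{X\in\cC\}$ has positive measure, there are infinitely many such fields $X'$.
\end{theorem}

\begin{proof}
Denote points of $\R^{1+n}$ by $\mathbf x$, and let $dm=e^{-|\mathbf x|}d\mathbf x$ on $\Omega$. Let $Z$ be a bounded field, continuous almost everywhere, with values in $K\cup\cV$ almost everywhere, and let $\eta'>0$.

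At each continuity point $\mathbf x$ with $Z(\mathbf x)\in\cV$, apply Lemma~\ref{cube} to $Z(\mathbf x)$ and $\eta'$. Transfer the potential by \eqref{scal} to a cube $I'\subset\Omega$ centred at $\mathbf x$, of side at most $1$. The values of $Z(\mathbf x)+\cP\Psi$ form a compact subset of $\cV$ which does not depend on $I'$. Hence, for all small enough $I'$, we have $Z+\cP\Psi\in\cV$ on $I'$, $\|\Psi\|_*\le\eta'$, and
$$
\int_{I'}|\cD(Z+\cP\Psi)|\le2\eta'|I'|,\qquad \int_{I'}|\cP\Psi|^2\le C\int_{I'}\big(|\cD(Z)|+2\eta'\big).
$$
By Vitali's theorem, finitely many disjoint cubes of this kind cover $\{Z\in\cV\}$ up to a set of $m$-measure $\eta'$. Let $\Psi$ now be the sum of their potentials. Then $Z+\cP\Psi$ has the properties assumed for $Z$, we have $\|\Psi\|_*\le\eta'$, and
$$
\int|\cD(Z+\cP\Psi)|\,dm\le C\eta',\qquad \int|\cP\Psi|^2dm\le C\int|\cD(Z)|\,dm+C\eta' .
$$

We iterate this step from $Z=X$, with $\eta'=4^{-j}\eta$ at step $j$. For $j\ge2$ we get $\|\cP\Psi_j\|_{L^2(m)}\le C2^{-j}\sqrt\eta$, so the series converges almost everywhere. At each point, every partial sum equals $X$ or belongs to $\cV$. The limit has zero defect by dominated convergence.

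As $\eta\to0$, the fields $X'$ converge to $X$ in the sense of distributions. If $\{X\in\cC\}$ has positive measure, none of them equals $X$, because $\cC\cap K=\emptyset$. So infinitely many of them are distinct.
\end{proof}

\begin{remark}\label{use}
Suppose that $X$ is a subsolution on $[0,T[$, that it satisfies the assumptions of Theorem~\ref{hp} on an open set $\Omega\subset\,]0,T[\times\R^n$, and that $X\in K$ almost everywhere outside $\Omega$. The terms $\cP\Psi_j$ do not contribute to the left-hand sides of \eqref{weak}--\eqref{ent}. Therefore $u'=u+\sum_j\partial_t\psi_j$ is an entropy solution with the same data, equal to $u$ outside $\Omega$. It is conservative if $X$ satisfies \eqref{ent} with equality. Distinct fields $X'$ give distinct solutions.
\end{remark}

\begin{remark}\label{remKMS}
For $n=1$ and $\beta=0$, identify $X$ with the $3\times2$ matrix whose rows are $(v,p)$, $(\rho,v)$ and $(e,-F)$. Then $K$ is, up to notation, the set considered in~\cite{KMS}, and the elements of $\Lambda$ have rank at most one. Every weak limit of the measures $\pi_j$ is a laminate carried by $K\cap\{|z|\le\mu\}$ with barycentre $X$. Thus, under \eqref{H} and for every $\mu>0$, the rank-one convex hull of this piece of surface contains the five-dimensional set $\cV$.
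\end{remark}

\section{Non-uniqueness for the acoustic case}\label{sec4}

From now on $\kappa_*$ and $\epsilon_0$ are fixed, and $\delta$ is small depending on them.

\subsection{Proof of Point 1 of Theorem \ref{Th1}}\label{sec41}

We divert a part of the energy lost in the shock into a wedge which opens slightly faster than sound. Let $\sigma=1+\epsilon_0/4$ and $\sigma'=1+\epsilon_0/2$. The function of two variables
$$
\psi_0(t,s)=\frac{(\sigma t-|s|)_+^2-\sigma(t-|s|)_+^2}{2(\sigma^2-1)}
$$
equals $(\sigma t^2-s^2)/(2\sigma+2)$ for $|s|<t$. It is thus piecewise quadratic and of class $C^{1,1}$. It vanishes outside $\{|s|<\sigma t\}$, and $(\partial_t^2-\partial_s^2)\psi_0=1$ almost everywhere in this set.

After a translation and a rotation, the shock point is the origin and the shock is $\Sigma=\{x_1=\chi(t,x')\}$, with $\chi\in C^2$, $\chi(0)=0$ and $\nabla_{x'}\chi(0)=0$. By Section~\ref{sec2}, near the origin we have $|\chi_t|<\sigma$ and, as measures,
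\begin{equation}\label{diss}
\partial_t\cE-\div(hv)\le-c_1\,dt\,dx'\big|_\Sigma\qquad\text{for some }c_1>0 .
\end{equation}
Near the origin, put
$$
\hat t=t-|x'|^2,\quad \hat x=x_1-\chi(|x'|^2,x'),\quad \cW=\{|\hat x|<\sigma\hat t,\ t<t_1\},\quad \psi=\kappa_*\psi_0(\hat t,\hat x).
$$
The set $\cW$ lies in $\{t>0\}$ and shrinks to the origin as $t_1\to0$. Its edge $\{\hat t=\hat x=0\}$ lies on $\Sigma$. Its two faces lie on opposite sides of $\Sigma$, because $|\chi_t|<\sigma$. The functions $\nabla_{x'}\hat t$, $\nabla_{x'}\hat x$ and $\partial\psi_0$ vanish at the origin. Hence $|\partial^2\psi|\le C(\epsilon_0)$ for small $t_1$, and
$$
\psi_{tt}-\Delta\psi=\kappa_*+o(1)\quad\text{in }\cW,\qquad\text{as }t_1\to0 .
$$

Let $X$ be the $K$-valued field associated with $u$. For $t<t_1$ and small $\theta>0$, set
$$
X^\theta=X+\theta\,\mathbf 1_{\cW}\Big(\psi_{tt},\ \nabla\psi_t,\ \Delta\psi,\ 1,\ \sigma'\operatorname{sgn}(x_1-\chi)\,e_1\Big).
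$$
Its first components are the derivatives of $u+\theta\psi_t$, and the equation in \eqref{lin} holds. The space-time divergence of $\mathbf 1_{\cW}\,(1,\sigma'\operatorname{sgn}(x_1-\chi)e_1)$ equals $(\sigma-\sigma')\,dt\,dx'\le0$ on each face of $\cW$, equals $2\sigma'dt\,dx'$ on $\Sigma\cap\cW$, and vanishes elsewhere. By \eqref{diss}, $X^\theta$ is a subsolution if $2\sigma'\theta\le c_1$.

The differential of $(R,\cE,-hv)$ at $z=0$ is $(p,v)\mapsto(p,0,0)$. Therefore, in $\cW$,
$$
\cD(X^\theta)=\theta\Big[(-\kappa_*,\,1,\,\pm\sigma'e_1)+o(1)+O(\delta+\theta)\Big],
$$
where the constant in the last term does not depend on $u$. For small $\delta$, and then small $t_1$ and $\theta$, we have $X^\theta\in\cC$ almost everywhere in $\cW$. The field $X^\theta$ is continuous in $\cW$ outside finitely many hypersurfaces. Theorem~\ref{hp} and Remark~\ref{use}, with $\Omega=\cW$, conclude the proof.\qed

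\subsection{Proof of Point 2 of Theorem \ref{Th1}}\label{sec42}

We use the following classical results. Consider a one-dimensional system of conservation laws which is strictly hyperbolic near a constant state, each field being genuinely non-linear or linearly degenerate. Consider data which are $L^1$ perturbations of this state, with small total variation.
\begin{description}
\item[(a)] Glimm's scheme yields a global weak solution whose total variation is bounded by a constant times that of the data. These solutions form a semigroup which is Lipschitz in $L^1$, uniformly in time, and has finite propagation speed~\cite{Glimm,B95,Bbook}.
\item[(b)] The solution is continuous outside a countable set and countably many Lipschitz curves. At each point of these curves outside a countable set, it has limits from both sides, which satisfy the Rankine--Hugoniot and Lax conditions~\cite[Chapter~10]{Bbook}.
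\item[(c)] If all fields are genuinely non-linear and the perturbation has compact support, the solution tends uniformly to the constant state as $t\to\infty$~\cite{DP75,Liu}.
\end{description}

We look for a subsolution with defect $(-\kappa_*E,E,0)$, in which the energy lost in shocks stays where it was lost. So we solve
\begin{equation}\label{3x3}
v_t=p_x,\qquad (R-\kappa_*E)_t=v_x,\qquad (\cE+E)_t=(hv)_x,
\end{equation}
with data $(z,E)=(z_0,0)$. The three conserved quantities are coordinates near the origin. By \eqref{id}, the quasi-linear form of \eqref{3x3} consists of $E_t=0$ and of
\begin{equation}\label{2x2}
v_t=p_x,\qquad R_t=v_x .
\end{equation}
Thus there is a linearly degenerate field of speed $0$, and there are two acoustic fields, whose speeds solve $r'(p)\lambda^2+\beta v\lambda=1$. At the origin $\lambda_\pm=\pm1$, and the derivative of $\lambda_\pm$ along its eigenvector $(1,\mp1)$ is $\pm\kappa\ne0$. So (a) and (b) apply.

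The function $z$ solves the closed system
\begin{equation}\label{mod}
v_t=p_x,\qquad (R+\kappa_*\cE)_t=\big((1+\kappa_*h)v\big)_x ,
\end{equation}
and Glimm's approximations for \eqref{3x3} project onto those for \eqref{mod}. The pair $(\cE,-hv)$ is an entropy pair for \eqref{mod}. It is strictly convex in the conserved variables near $0$, since $D\cE(0)=0$ and $D^2\cE(0)>0$. Hence weak Lax shocks dissipate $\cE$.

It follows from the last equation of \eqref{3x3} that $E$ is non-decreasing in time in the solution of each Riemann problem. Therefore Glimm's approximations satisfy $E\ge0$, and so does their limit. By (a), $|z|+E\le C\delta$. Set $u=u_0+\int_0^tp\,dt'$ and
$$
X=(z,\ R-\kappa_*E,\ \cE+E,\ -hv).
$$
This is a subsolution with equality in \eqref{ent}. It lies in $K$ where $E=0$ and in $\cC$ where $E>0$, and by (b) it is continuous almost everywhere. Theorem~\ref{hp} and Remark~\ref{use} give a global conservative solution.

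Let now $z_0\neq0$ have compact support. Applying (a) and (c) to \eqref{mod}, we find
\begin{equation}\label{decay}
\int\cE(z(t))\,dx\le C\|z(t)\|_{L^\infty}\|z_0\|_{L^1}\longrightarrow0\qquad(t\to\infty).
\end{equation}
On the other hand $\int(\cE+E)\,dx=\int\cE(z_0)\,dx>0$ for all $t$. So $\{E>0\}$ has positive measure, and we obtain infinitely many solutions.\qed

\subsection{Proof of Point 3 of Theorem \ref{Th1}}

We first construct a radial entropy solution with a shock. Let $z^\infty(t,s)$ be the solution of the planar system \eqref{2x2} given by (a), with data $(g,f')$. As in \eqref{decay}, there is a time $T$ at which it has lost half of its energy.

Fix a bounded interval which contains in its interior the domain of influence of the support of the data up to time $T$. Choose smooth functions $b_\ell(s)$, equal to $(1+s/\ell)^{n-1}$ on this interval and to $1$ outside a fixed larger one, with $b_\ell\to1$ in $C^1$ as $\ell\to\infty$. Consider the system
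$$
v_t=p_s,\qquad (bR)_t=(bv)_s,\qquad b_t=0,\qquad (p,v,b)|_{t=0}=(g,f',b_\ell).
$$
It has the two acoustic fields and a linearly degenerate field of speed $0$, so (a) and (b) apply. Its solution $z^\ell$ converges to $z^\infty$ in $L^1$ at time $T$. Since $(0,0,b_\ell)$ is stationary, $z^\ell$ is supported in the chosen interval for $t\le T$. Hence
$$
u(t,x)=f(|x|-\ell)+\int_0^tp^\ell(t',|x|-\ell)\,dt'
$$
satisfies \eqref{weak} on $[0,T[\times\R^n$.

The pair $(b\cE,-bhv)$ is an entropy pair. By the chain rule for functions of bounded variation, the measure $(b\cE)_t-(bhv)_s$ is carried by the jump curves. As $b_\ell$ is continuous, the jumps are Lax shocks of \eqref{2x2}, so this measure is non-positive. Thus $u$ is an entropy solution. For large $\ell$ the measure is not zero, by the choice of $T$.

By (b), there is then a Lipschitz curve $|x|=\chi(t)$ and a time $t_0\in\,]0,T[$ at which the limits from its two sides exist and differ. By \eqref{shock}, for $t$ near $t_0$ the dissipation on this curve has a density bounded from below, and $|\chi'|<\sigma$.

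We now repeat Section~\ref{sec41}, where the smoothness of $\chi$ served only to define $\hat x$. This time we take $\hat t=t-t_0$, $\hat x=|x|-\chi(t_0)$ and $\cW=\{|\hat x|<\sigma\hat t,\ \hat t<t_1\}$. We replace the last two components of the perturbation by
$$
\Big(\frac{\chi(t_0)}{|x|}\Big)^{n-1}\Big(1,\ \sigma'\operatorname{sgn}\big(|x|-\chi(t)\big)\frac x{|x|}\Big).
$$
This field is divergence free on each side of the shock. Its contributions on the faces and on the shock are those of Section~\ref{sec41}, up to a positive factor which tends to $1$ as $t_1\to0$. Again $\psi_{tt}-\Delta\psi=\kappa_*+o(1)$ in $\cW$. So $X^\theta$ is a subsolution with values in $\cC$ on $\cW$, and it is continuous almost everywhere by (b). We conclude as before.\qed

\subsection{Proof of Point 4 of Theorem \ref{Th1}}

Let $\theta=\epsilon_0/2$ and
$$
X=\Big(\partial\bar u,\ \bar u_t-\kappa_*\theta,\ \tfrac12|\partial\bar u|^2+\theta,\ -\bar u_t\nabla\bar u\Big).
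$$
This field is continuous and satisfies \eqref{lin} with equality. Its defect is $(-\kappa_*\theta,\theta,0)+O(\delta^2)$, so it takes its values in $\cC$. Theorem~\ref{hp} with $\Omega=\R^{1+n}$ gives solutions $u'=\bar u+\sum_j\partial_t\psi_j$ which conserve the energy locally and satisfy $|u'-\bar u|\le\eta$.\qed

\section{Non-uniqueness for gas dynamics}\label{sec5}

Fix a state $(\tau_0,U_0)$, and let $P_0=P(\tau_0)$, $c_0=(-P'(\tau_0))^{1/2}$ and $k=c_0/P_0$. With the time $c_0t$ and the unknowns
$$
p=\frac{P-P_0}{c_0},\qquad v=U_0-U,\qquad r(p)=c_0(\tau_0-\tau),
$$
the equations in \eqref{psys} become \eqref{2x2} with $\beta=0$. Only a compact range of $p$ will occur, and we extend $r$ smoothly outside it. The function $\cE$ differs from the physical energy by an affine function of $(\tau,U)$, so the two entropy inequalities are equivalent. Since $r'(p)=(1+kp)^{-1-1/\gamma}$, we find
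$$
\kappa=\frac{(\gamma+1)k}{2\gamma},\qquad \Gamma=\frac{(\gamma+1)(\gamma-3)k^2}{4\gamma^2}.
$$
Thus \eqref{H} holds at every state when $\gamma\ne3$.

By Wagner's theorem~\cite{Wagner}, the change to Eulerian coordinates is a one-to-one correspondence between bounded weak solutions away from vacuum, and it preserves entropy inequalities and equalities. It is therefore enough to work in Lagrangian coordinates.

\subsection{Proof of Point 1 of Theorem \ref{Th2}}

After a reflection, the right-moving wave of the self-similar solution is a shock. We normalize at the middle state, which becomes $z=0$, and call the data $z_L$ and $z_R$. Then $p_R<0$.

The states reached from $z_L$ by an admissible left-moving wave form a $C^1$ curve $v=V_L(p)$, with $V_L(0)=0$ and $V_L'>0$. A state $z$ near $0$ with defect $(-\kappa_*\theta,\theta,0)$ is joined to $z_R$ by a right-moving jump satisfying $v_t=p_x$ and $\rho_t=v_x$ if
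$$
v=v_R-\sqrt{(p-p_R)\big(r(p)-\kappa_*\theta-r(p_R)\big)} .
$$
For $\theta=0$ this curve passes through the origin with negative slope. So for small $\theta>0$ the two curves meet at a point $z_\theta=O(\theta)$. Let $s_\theta>0$ be the speed of the jump.

We define $X$ as follows. For $x<0$ it is the admissible wave from $z_L$ to $z_\theta$, with zero defect. For $0<x<s_\theta t$ it is the state $z_\theta$ with defect $(-\kappa_*\theta,\theta,0)$. For $x>s_\theta t$ it is $z_R$, with zero defect.

All fluxes are continuous across $x=0$. On $x=s_\theta t$ the energy inequality is strict for $\theta=0$, so it holds for small $\theta$. Hence $X$ is a subsolution, and $X\in\cC$ in $\Omega=\{0<x<s_\theta t\}$. Theorem~\ref{hp} and Remark~\ref{use}, with $\mu<1/(2k)$, give the result.\qed

\subsection{Proof of Points 2 and 3 of Theorem \ref{Th2}}

Point~2 is Point~2 of Theorem~\ref{Th1} with $\mu<1/(2k)$.

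For $\gamma>1$, the full Euler system consists of the three relations \eqref{psys} with equality, where $e_i$ is an independent unknown and $P=(\gamma-1)e_i/\tau$. The specific entropy is $\mathcal S=\log(P\tau^\gamma)$, and the entropy conditions are $\partial_t\Phi(\mathcal S)\ge0$ for non-decreasing $\Phi$. The solutions of Point~2, with $e_i=\tau^{1-\gamma}/(\gamma-1)$, solve this system and have $\mathcal S\equiv0$. They thus satisfy all these conditions.\qed

\appendix
\section{Proof of Proposition \ref{pulse}}\label{app}

We look for $X+Y$ as the state with $z$-component $z+a(1,-\xi)$ such that
$$
\xi=\frac\beta2v+(q+al)\,\omega,\qquad \cN(X+Y)=m_1a^3(1,-\omega,y_1),
$$
where $l$ and $m_1$ are real unknowns. Write $M=ma^3$. We regard $m$, $w$, $\omega$, $y/a$ and $y_1/a$ as parameters ranging over a compact set. By the definition of $q$,
\begin{equation}\label{Qa}
Q=\Big|\xi-\frac\beta2v\Big|^2-q^2=a(2ql+al^2).
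\end{equation}
The difference of defects $(d_*,E_*,J_*)$ is $a^3$ times a smooth function of $z$, $a$, $l$, $m_1$ and the parameters. For $z=0$, Eq.~\eqref{A0} gives
\begin{equation}\label{star}
\begin{gathered}
E_*=(m_1-m)a^3+O(a^4),\qquad J_*=-(m_1+mw)a^3\omega+O(a^4),\\
d_*+\kappa E_*=O(a^4).
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Step 1. The jump relations.}
By Section~\ref{sec2}, $Y\in\Lambda$ if $aQ=H_d$ and $\tilde H_E=\xi\cdot\tilde H_J$. We divide the first equation by $a^2$ and the second by $a^3$. By \eqref{Hform}, \eqref{J2} and \eqref{Qa}, the resulting equations are smooth up to $a=0$. For $z=0$ and $a=0$ they read
$$
2l=-\kappa,\qquad -l-\tfrac23\kappa+2m_1-m(1-w)=0 .
$$
This system is affine in $(l,m_1)$, with a constant invertible matrix. The implicit function theorem gives, for small $\epsilon$ and uniformly in the parameters, a smooth solution
$$
l=-\frac\kappa2+O(\epsilon),\qquad m_1=\frac{1-w}2m+\frac\kappa{12}+O(\epsilon).
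$$
This proves \eqref{p1} and the bounds on $Y$.

\medskip\noindent\textbf{Step 2. The terms of order $a^2$.}
Let $H=(H_d,H_E,H_J)$. Since $\cD(X)=O(a^3)$ and $Y=O(a)$,
$$
D\cN(X)Y=A(z)H+O(a^4).
$$
It is thus enough to prove \eqref{p2} for $A(z)H$. For every small $z$, Eq.~\eqref{Hform} gives, up to $O(a^3)$,
$$
H_d=\frac{a^2}2\big(r''-\beta|\xi|^2\big),\qquad \tilde H_E=\frac{a^2}2\big(r'+|\xi|^2\big),\qquad \tilde H_J=a^2\Big(\xi-\frac\beta2v\Big).
$$
Using $Q=O(a)$, we deduce, again up to $O(a^3)$,
$$
\tilde H_E-\frac\beta2v\cdot\tilde H_J=a^2q^2,\qquad \tilde H_J=a^2q\,\omega,\qquad H_d+\beta\tilde H_E=\frac{a^2}2(r''+\beta r').
$$
By \eqref{A}, this means that $A(z)H=a^2(1,\omega,0)+O(a^3)$. Consequently
$$
A(z)H=g\,a^2\,(1,\ \omega+aW_1,\ aS_1),\qquad g=1+O(a),
$$
where $W_1$ and $S_1$ are smooth functions of $z$, $a$ and the parameters. It remains to show that $W_1=\frac\kappa2\omega$ and $S_1=1$ for $z=0$ and $a=0$.

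\medskip\noindent\textbf{Step 3. The terms of order $a^3$.}
Let $z=0$. Then $\xi=(1+al)\omega$, and $A(0)H=\big(H_E,H_J,\frac6\Gamma(H_d+\kappa H_E)\big)$. By \eqref{A}, the vector $J_*$ is parallel to $\omega$, and hence so is $H_J$. The relation $H_E=\xi\cdot H_J$ gives
$$
\frac{H_J}{H_E}=\frac\omega{1+al}=\Big(1+\frac\kappa2a\Big)\omega+O(a^2),
$$
which is the claim for $W_1$.

Next, $|\xi|^2=1-\kappa a+O(a^2)$ and $r''(0)=\beta-2\kappa$. Thus \eqref{Hform} yields
\begin{align*}
H_d&=-\kappa a^2+\Big(\frac{r'''(0)}6+\frac{\beta\kappa}2\Big)a^3+d_*+O(a^4),\\
H_E&=a^2+\Big(\frac\beta6+\frac{r''(0)}3-\frac\kappa2\Big)a^3+E_*+O(a^4)
=a^2+\Big(\frac\beta2-\frac{7\kappa}6\Big)a^3+E_*+O(a^4).
\end{align*}
By the last relation in \eqref{star},
$$
H_d+\kappa H_E=\frac{r'''(0)+6\beta\kappa-7\kappa^2}6\,a^3+O(a^4)=\frac\Gamma6a^3+O(a^4).
$$
Hence $S_1=1$ for $z=0$ and $a=0$, and \eqref{p2} is proved.\qed

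\end{document}
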